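\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}[subsection]{Theorem}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{lem}[subsection]{Lemma}
\newtheorem{cor}[subsection]{Corollary}
\newtheorem{conj}[subsection]{Conjecture}
\newcommand{\BA}{\mathbb A}\newcommand{\BC}{\mathbb C}\newcommand{\BK}{\mathbb K}
\newcommand{\BN}{\mathbb N}\newcommand{\BP}{\mathbb P}\newcommand{\BT}{\mathbb T}
\newcommand{\BZ}{\mathbb Z}
\newcommand{\CA}{\mathcal A}\newcommand{\CF}{\mathcal F}\newcommand{\CH}{\mathcal H}
\newcommand{\CK}{\mathcal K}\newcommand{\CO}{\mathcal O}\newcommand{\CR}{\mathcal R}
\newcommand{\CV}{\mathcal V}\newcommand{\CW}{\mathcal W}
\newcommand{\fa}{\mathfrak a}\newcommand{\fg}{\mathfrak g}\newcommand{\fp}{\mathfrak p}
\newcommand{\ft}{\mathfrak t}\newcommand{\fM}{\mathfrak M}
\newcommand{\be}{\mathbf e}\newcommand{\bn}{\mathbf n}\newcommand{\sg}{\mathsf g}
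\newcommand{\sw}{\mathsf w}\newcommand{\sQ}{\mathsf Q}\newcommand{\sF}{\mathsf F}
\newcommand{\ep}{\epsilon}
\DeclareMathOperator{\Bun}{Bun}\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\tr}{tr}\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Spec}{Spec}\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Li}{Li}\DeclareMathOperator{\rk}{rk}

\begin{document}

\title{$K$-theoretic instanton counting with matter in all types}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The $K$-theoretic Nekrasov partition function is a generating series of
equivariant Euler characteristics on the moduli spaces of framed $G$-bundles on
the plane. In the presence of matter its usual definition needs a quiver
description of these spaces. We define it for every simply connected semisimple
group $G$, every matter representation and every Chern--Simons term. Under an
explicit inequality on the weights we prove the blowup equations proposed by
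Kim--Kim--Lee--Lee--Song. This covers the groups $G_2,F_4,E_6,E_7$ with up to
$4,3,4,3$ fundamental hypermultiplets, and spin groups with vector and spinor
matter. When the inequality is strict, we prove that the prepotential converges
and is the prepotential of an algebraic integrable system of principally
polarized abelian varieties.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{}
Let $\Bun^d_G$ be the moduli space of $G$-bundles of charge $d$ on
$\BP^1\times\BP^1$ trivialized at infinity. It is the open affine zastava space
attached to a maximal parabolic subalgebra of $\widehat\fg$, see~\cite{bfg}. For
$G=SL_N$ the affine zastava spaces have a description by quivers. Finkelberg and
Rybnikov~\cite{fr} obtained such a description for $Sp_N$ by imposing
selfadjointness on the type $A$ data, and found that the same recipe produces
extra components for $SO_N$. No quiver description is known for the exceptional
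groups.

One of the main uses of these descriptions is to compute characters. In type $A$
the Euler characteristics of tautological bundles on the Gieseker spaces form the
$K$-theoretic partition function of Nekrasov~\cite{ne}. Nakajima and
Yoshioka~\cite{ny2} showed that for the structure sheaf it satisfies certain
bilinear \emph{blowup equations}. They deduced that its limit, the
\emph{prepotential}, is given by the periods of Seiberg--Witten curves.
Chern--Simons terms were treated in~\cite{gny,ny3}.

\subsection{}
The blowup equations involve only roots and weights, so they can be written down
for any group. This was done by Keller and Song~\cite{ks} without matter, and by
Kim, Kim, Lee, Lee and Song~\cite{kklls} with matter in a representation $R$.
Outside of the quiver cases there are two problems with the latter proposal. The
function that should satisfy the equations has not been defined, since the
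vector bundle on $\Bun^d_G$ attached to $R$ has no preferred extension to the
boundary. Moreover, the equations are overdetermined, so it is not clear that
they have a solution at all.

The first goal of this paper is to solve both problems. We construct a partition
function $Z$ for any simply connected semisimple $G$, any $R$ and any
Chern--Simons term (Theorem~\ref{Z}). We prove that $Z$ satisfies the blowup
equations whenever an explicit inequality on the weights holds
(Theorem~\ref{blowup}). In particular, we obtain the equations
$$Z*_kZ=Z,\qquad 0\le k\le h^\vee-\kappa_R/2,$$
for $G_2,F_4,E_6,E_7$ with at most $4,3,4,3$ copies of the smallest
representation, for symplectic groups with fundamental matter, and for spin
groups with vector and spinor matter (Corollary~\ref{list}). Here $h^\vee$ is the
dual Coxeter number, $\kappa_R$ is the Dynkin index, and $*_k$ is the sum over
the coroot lattice given in~\eqref{star}.

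\subsection{}
The second goal is the five-dimensional Nekrasov conjecture. For general $(G,R)$
there is no uniform candidate for a Seiberg--Witten curve. What the physics
predicts in every case is that the prepotential comes from \emph{some} algebraic
integrable system. We prove this when the inequality on the weights is strict
(Theorems~\ref{conv} and~\ref{sw}). Namely, the prepotential $\sF$ converges, and
the complex tori with period matrix $\partial_a^2\sF$ extend to an algebraic
family of principally polarized abelian varieties with an algebraic symplectic
form. This applies, for instance, to $E_6$ with three copies of $\mathbf{27}$ and
to $E_7$ with two copies of $\mathbf{56}$.

\subsection{}
As in~\cite{fr}, we cut out the $G$-bundles inside a space of type $A$. We use a
product of Gieseker spaces and keep only the closure of the locus of bundles; for
related constructions see~\cite{bfg,ba}. This closure is singular, but it has a
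local product structure (Proposition~\ref{glue}). It follows that its Euler
characteristics satisfy a recursion for the residues at their poles. We show that
the solutions of this recursion are closed under $*_k$ (Theorem~\ref{product}),
and we single out one solution by its behavior at infinity.

Recursions for residues go back to Zamolodchikov~\cite{z}; for unitary gauge
groups see~\cite{sb}. The symmetric form they take after multiplication by the
perturbative factor appears, in cohomology, in~\cite{bfm}. The use of
factorization to bound the poles of $\log Z$ is due to Braverman and
Etingof~\cite{be} and Okounkov~\cite{o}, and our argument is a variant of the
latter; see also~\cite{kr}. Blowup equations with a scalar factor and with Wilson
loops were proposed in~\cite{hsw} and~\cite{kkk}. Our inequality is a relative of
the positivity condition of~\cite{ims}. The polynomiality of the Taylor
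coefficients of the blowup theta function is familiar from Donaldson
theory~\cite{fs,egm}. Here we use it in the opposite direction, to construct the
algebraic family. Convergence of instanton sums for unitary quivers is studied by
other methods in~\cite{lf}.

\subsection{}
We do not treat half-hypermultiplets, and our inequality fails for some theories
with many flavors that are expected to exist. We compare $Z$ with Nekrasov's
formula in type $A$ (see~\ref{examples}), but not with the contour integrals for
the other classical groups. We do not write down spectral curves for our
integrable systems.

\section{A Gieseker approach to instantons for arbitrary groups}

\subsection{Notation}
Let $G=\prod_{i\in I}G_i$ be a simply connected complex semisimple group of rank
$l$ with simple factors $G_i$. Let $T,W,\Delta,P,Q^\vee$ be its maximal torus,
Weyl group, roots, weight lattice and coroot lattice. Let $(\,,)$ be the
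$\BC^I$-valued form on $\ft=\Lie T$ whose $i$-th component is the invariant form
of $G_i$ for which the short coroots have square length $2$. For $n\in Q^\vee$ we
set $d(n)=(n,n)/2\in\BN^I$. The index $\kappa_V\in\BN^I$ of a representation $V$
is defined by $\tr_V(a^2)=\kappa_V\cdot(a,a)$. We write $|d|=\sum d_i$,
$q^d=\prod q_i^{d_i}$ and $\mathbf 1=(1,\ldots,1)$.

Let $S=\BP^1\times\BP^1\supset\BA^2$ have coordinates $x,y$, and let
$D=S\setminus\BA^2$. We write the points of $\BT=T\times(\BC^*)^2$ as
$(e^a,t_1,t_2)$ with $t_j=e^{\ep_j}$. The functions $x,y$ have characters
$t_1^{-1},t_2^{-1}$. We set
$$\hbar=(1-t_1^{-1})(1-t_2^{-1}),\qquad
\be\Big(\sum n_we^w\Big)=\prod(1-e^{-w})^{n_w}.$$
For a vector bundle $M$, accordingly, $\be(M)=\sum(-1)^j\Lambda^jM^*$.

We fix nontrivial representations $R_1,\ldots,R_f$ (the \emph{matter}), with sum
$R$ and masses $m_1,\ldots,m_f$. We also fix a virtual representation $C$ (the
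\emph{Chern--Simons term}). Given characters or $K$-classes $M=(M_V)$ indexed by
these representations, we set
$$\Psi(M)=\det M_C\cdot\prod_j\be(e^{m_j}M_{R_j}).$$

A $G$-bundle $E$ on $S$ trivialized along $D$ has a charge $d\in\BN^I$ with
$c_2(E_V)=\kappa_V\cdot d$. The bundle $E_V(-D)$ has cohomology in degree $1$
only. In particular, $\Bun_G^d$ is smooth, with tangent spaces $H^1(\ad E(-D))$.

\subsection{Framed sheaves}
Choose a finite list $(V_\nu)$ of nontrivial representations. It should begin
with the fundamental representations $V_1,\ldots,V_l$, contain the $R_j$, and
have $C$ as an integral combination, up to trivial summands, which play no role.
Put $V=\bigoplus V_\nu$ and $H=\prod GL(V_\nu)\supset G$. The linear map
$d\mapsto\bn(d)=(\kappa_{V_\nu}\cdot d)_\nu$ is injective.

For $\bn=(n_\nu)$ let $\fM_\bn$ be the product of Gieseker spaces parametrizing
the torsion free sheaves $\CF=\bigoplus\CF_\nu$ on $S$ with $c_2(\CF_\nu)=n_\nu$
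and with framings $\CF_\nu|_D=V_\nu\otimes\CO_D$. We use the following standard
facts, see~\cite{ny1,bfg}.

The spaces $H^1(\CF_\nu(-D))$ form a vector bundle $\CV_\nu$ of rank $n_\nu$.
There is a projective morphism from $\fM_\bn$ to its affinization $\fM^0_\bn$,
which records the double duals of the $\CF_\nu$ and their cycles of
singularities. The dilations of $\BA^2$ contract $\fM^0_\bn$ to a point, the
vertex. Finally, a family $\CF$ over a ring $A$ has monic polynomials
$Q_1\in A[x]$, $Q_2\in A[y]$ of degree $\sum n_\nu$, the characteristic
polynomials of the two ADHM operators. On each of the open sets $\{Q_1\ne0\}$ and
$\{Q_2\ne0\}$ of $S_A$ there is a unique trivialization of $\CF$ compatible with
the framing. We call these trivializations \emph{canonical}.

\subsection{The schemes $Y_\bn$ and $X^d$}\label{XY}
Let $\sg(x,y)$ be the transition function between the two canonical
trivializations. It takes values in $H$, and its expansion in $x^{-1},y^{-1}$ is
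$1$ modulo $x^{-1}y^{-1}$. We define $Y_\bn\subset\fM_\bn$ as the closed
subscheme where $\sg$ takes values in $G$.

A family lies in $Y_\bn$ if and only if it has a reduction to $G$, compatible
with the framing, away from a closed subset of $\BA^2_A$ finite over the base.
Such a reduction is unique. Indeed, $H/G$ is affine. So a reduction extends to
the whole locally free locus, and in the canonical trivializations it is constant
along the projective lines. For the same reason a closed point $\CF\in Y_\bn$ has
$\CF^{\vee\vee}=E_V$ for a framed $G$-bundle $E$, and $E$ is determined by $\sg$.

Thus the open subscheme of locally free sheaves in $Y_{\bn(d)}$ is $\Bun^d_G$. We
define $X^d$ as its closure. It is empty unless $d\in\BN^I$.

These schemes factorize. If $Q_1=Q'Q''$ with $Q',Q''$ monic and coprime, we can
glue $\CF|_{Q''\ne0}$ to the trivial bundle on $\{Q'\neq0\}$, and vice versa. This
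identifies the families $\CF$ with the pairs $(\CF',\CF'')$ having polynomials
$Q',Q''$. The identification is commutative and associative. It respects
reductions to $G$ and local freeness, hence also the closures $X^d$. It gives
$\CV_\nu=\CV'_\nu\oplus\CV''_\nu$, because $\CV_\nu$ is the space of sections of
the first direct image of $\CF_\nu(-D)$ on the $x$-line, a torsion sheaf
supported on $\{Q_1=0\}$.

\subsection{Root bundles}\label{root}
We call a character of $\BT$ \emph{polar} if it has the form
$$\lambda=\alpha(a)+r\ep_1+s\ep_2,\qquad\alpha\in\Delta,\quad r,s\ge1.$$
Two proportional polar characters are equal. Let $E_\lambda$ be the framed bundle
with $\sg=\exp(x^{-r}y^{-s}e_\alpha)$. Its stabilizer in $\BT$ is
$\BT_\lambda=\ker e^\lambda$. In the root subgroup $SL_2$ we have
$$\begin{pmatrix}1&x^{-r}y^{-s}\\0&1\end{pmatrix}
\begin{pmatrix}0&-y^{-s}\\y^s&x^r\end{pmatrix}=
\begin{pmatrix}x^{-r}&0\\y^s&x^r\end{pmatrix}.$$
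This trivializes $E_\lambda$ over $\BA^2$. In this trivialization $\BT_\lambda$
acts on the fiber through $e^{a'}\in T$, where
$$a'=a+r\ep_1\alpha^\vee.$$
For any representation $U$, we compare $E_{\lambda,U}(-D)$ with the acyclic bundle
$U\otimes\CO(-D)$ by localization on $S$. We find that the
$\BT_\lambda$-character of $H^1(E_{\lambda,U}(-D))$ is
\begin{equation}\label{N}
N_U=\big(\ch_U(a)-\ch_U(a')\big)/\hbar .
\end{equation}
Taking dimensions, we see that $E_\lambda$ has charge $rs\,d(\alpha^\vee)$.

\begin{lem}\label{fixed}
Let $\lambda_0\ne0$ be a character of $\BT$. Let $\CF\in Y_\bn$ be fixed by
$\ker e^{\lambda_0}$, and let $E$ be its $G$-bundle.

\textup{(a)} Either $E$ is trivial, or $\BZ\lambda_0$ contains a polar character
$\lambda$ and $\sg=\exp(c\,x^{-r}y^{-s}e_\alpha)$ with $c\ne0$.

\textup{(b)} If $\lambda_0\notin\BZ\ep_1\cup\BZ\ep_2$, then $\CF$ is locally free
off the origin. If $\lambda_0=\ep_1$, it is locally free off the $x$-axis.
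\end{lem}

\begin{proof}
The coefficients of $\log\sg$ have weights $\beta(a)+i\ep_1+j\ep_2$ with
$\beta\in\Delta\cup\{0\}$ and $i,j\ge1$. Only the weights in $\BZ\lambda_0$ can
occur. If $\lambda_0$ depends on $a$, such a weight is polar, and there is at most
one. Otherwise $\sg$ takes values in $T$. Being invertible on
$\{Q_1Q_2\ne0\}$, it is then a function of $x$ times a function of $y$, so
$\sg=1$. For (b), the singular points of $\CF$ are finite in number, so they are
fixed by the neutral component of $\ker e^{\lambda_0}$.
\end{proof}

\subsection{Local product structure}
Let $E=E_\lambda$ have charge $d'$. Let $\Sigma_E\subset Y_{\bn(d)}$ be the reduced
closed subscheme of the subsheaves of $E_V$ with quotient supported at the
origin. Let $\Sigma_0\subset Y_{\bn(d-d')}$ be defined in the same way for the
trivial bundle. Both are projective. We denote by $\widehat Y_E,\widehat Y_0$ the
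formal completions along them, by $\widehat X_E,\widehat X_0$ the corresponding
completions of $X^d,X^{d-d'}$, and by $\widehat B$ the completion of
$\Bun_G^{d'}$ at $E$. We let $\BT_\lambda$ act on $\widehat Y_0$ through
$(e^{a'},t_1,t_2)$.

\begin{prop}\label{glue}
There is a $\BT_\lambda$-equivariant isomorphism
$\Phi:\widehat B\times\widehat Y_0\to\widehat Y_E$. It identifies
$\widehat B\times\widehat X_0$ with $\widehat X_E$. In the equivariant $K$-theory
of $\Sigma_0$ we have $\Phi^*\CV_\nu=N_{V_\nu}+\CV_\nu$.
\end{prop}

\begin{proof}
Extend the trivialization of~\ref{root} to an equivariant trivialization of the
universal bundle on $\widehat B\times\BA^2$. This is possible order by order,
since $\BA^2$ is affine and $\BT_\lambda$ is diagonalizable.

Let $(E_A,\CF_A)$ be an $A$-point of $\widehat B\times\widehat Y_0$. The polynomial
$Q_2$ of $\CF_A$ is a power of $y$ modulo nilpotents, so $\CF_A$ is canonically
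trivialized on $\{y\ne0\}$. Using this and the chosen trivialization of $E_A$, we
glue $\CF_A|_{\BA^2}$ to $(E_A)_V|_{y\ne0}$. We get a sheaf on $\BA^1\times\BP^1$,
framed along $y=\infty$, with a reduction to $G$ off the origin. Modulo nilpotents
it agrees with $E_V$ off the origin. So over $x\ne0$ it is trivial on the vertical
lines, and has a unique trivialization extending the framing. We use this
trivialization to extend it to $S$. This defines an equivariant morphism $\Phi$
with the following two properties.

(i) Over $\BA^2$ the sheaves $\Phi(E_A,\CF_A)$ and $\CF_A$ are isomorphic, together
with their reductions.

(ii) If $\CF_A$ is a family of subsheaves of $V\otimes\CO$, then $\Phi(E_A,\CF_A)$
is the corresponding family of subsheaves of $(E_A)_V$.

By (ii), $\Phi$ restricts to an isomorphism $\Sigma_0\to\Sigma_E$. The formula for
$\Phi^*\CV_\nu$ follows from the cohomology sequence of
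$\CF_\nu\subset E_{V_\nu}$. To prove that $\Phi$ is an isomorphism, it remains to
show that it induces isomorphisms of the complete local rings at closed points.

Let $\CF$ be a point of $\Sigma_0$ or of $\Sigma_E$, with $G$-bundle $E'$. Let
$\fa\subset\ad E'$ be the subsheaf of the sections preserving $\CF$. It has finite
colength, so $H^2(\fa(-D))=0$. By~\ref{XY}, a deformation of $\CF$ in $Y$ is a
framed flat deformation with a reduction to $G$ off the origin. Its infinitesimal
automorphisms form the sheaf $\fa(-D)$. Call its restriction to $\BA^2$ the
\emph{local part}. Cover $S$ by $\BA^2$ and by affine open sets avoiding the
origin. On the latter, and on all the intersections, we are deforming $G$-bundles
on affine schemes. So the usual \v Cech argument shows that a deformation lifts
along a small extension with any prescribed lift of its local part. It also gives
exact sequences
$$0\to H^1(\fa(-D))\to T_\CF Y\to T^{\rm loc}\to0,$$
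$$0\to H^0(\ad E'/\fa)\to H^1(\fa(-D))\to H^1(\ad E'(-D))\to0,$$
where $T^{\rm loc}$ is the space of first order local parts. The last term of the
second sequence is $T_E\widehat B$ for $E'=E$, and is zero for the trivial bundle.

Thus the tangent spaces of the source and of the target of $\Phi$ have filtrations
with the same three quotients $H^0(\ad E'/\fa)$, $T_E\widehat B$, $T^{\rm loc}$.
By (i) and (ii), $d\Phi$ induces the identity on them, so it is bijective. Now
suppose that the image of a deformation $(E_A,\CF_A)$ lifts along a small
extension. By (i) the local part of $\CF_A$ lifts, so $(E_A,\CF_A)$ lifts. After
a correction by a tangent vector this lift has the prescribed image. Hence $\Phi$
is formally \'etale at every closed point, as required.

Finally, the locus of the sheaves that are not locally free is defined by the
zeroth Fitting ideal $\mathcal J$ of the direct image of
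$\mathcal Ext^1(\CF,\CO)$. This ideal commutes with base change, as $\CF$ has a
locally free resolution of length one. By (i) it is preserved by $\Phi$. The ideal
of $X$ in $Y$ consists of the functions killed by a power of $\mathcal J$, and
this description commutes with completion.
\end{proof}

\section{Partition functions}

\subsection{Localization}\label{loc}
Let a diagonalizable group $\BT'$ act on a quasiprojective scheme $X$. Let
$\fp\subset\BT'$ be an irreducible closed subset, and let $\BT'_\fp$ be the
smallest closed subgroup containing it. By Thomason's theorem~\cite{t}, direct
image from the fixed locus of $\BT'_\fp$ is an isomorphism on the complexified
Grothendieck groups of equivariant coherent sheaves, after localization at $\fp$.
If this fixed locus is proper, then for any class $\CK$ of vector bundles we
obtain an Euler characteristic $\chi(X,\CK)$ in the local ring of $\BT'$ at
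$\fp$. It does not change under the deformation to the normal cone of the fixed
subscheme. So it depends only on the formal neighborhood of the fixed locus and on
the restriction of $\CK$ to the reduced fixed locus.

\subsection{Correlators}
The ring $\BC[T]^W$ is the polynomial ring in the fundamental characters
$\sw_1,\ldots,\sw_l$. We set $\CW_j=\sw_j(a)-\hbar\CV_j$. In localized $K$-theory
this is the class of the derived fiber at the origin of the universal sheaf
$\CF_j$. For $\phi\in\BC[T]^W$ we define
$$\langle\phi\rangle=\sum_dq^d\,
\chi\big(X^d,\ \phi(\CW_1,\ldots,\CW_l)\,\Psi(\CV)\big).$$
We extend this linearly over the functions of $t_1,t_2,m,q$ and of any other
parameters. Since $G$ and the exchange of $x$ and $y$ act on $X^d$, the series
$\langle\phi\rangle$ for $\phi\in\BC[T]^W$ is $W$-invariant and symmetric in
$t_1,t_2$.

Let $\BK=\BC(t_1,t_2)[e^{\pm m_1},\ldots,e^{\pm m_f}]$. Let $\BK_0\subset\BK$ be
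the subring of the elements regular at $t_1=t_2=1$. Let $\CR$ and $\CR_0$ be
obtained from $\BK[T]$ and $\BK_0[T]$ by inverting all the elements
$1-e^{\alpha(a)+r\ep_1+s\ep_2}$, $\alpha\in\Delta$, $r,s\in\BZ$.

We define $\CH\subset\CR^W[[q]]$ as the space of the series $f=\sum q^df_d$ with
the following property. As functions of $a$, the $f_d$ have poles only along
$e^\lambda=1$ for polar $\lambda$. These poles are at most simple, and along
$e^\lambda=1$, in the notation of~\ref{root},
\begin{equation}\label{res}
(1-e^{-\lambda})f(a)=q^{rs\,d(\alpha^\vee)}\,
\frac{\Psi(N)}{\be(N_\fg-1)}\,f(a').
\end{equation}
The denominator does not vanish on any component, as the next proof shows. The
space $\CH$ is a $\BK[[q]]$-module, and it does not depend on the list $(V_\nu)$.

\begin{thm}\label{poles}
For $\phi\in\BC[T]^W$ the series $\langle\phi\rangle$ lies in $\CH$, and its
coefficients lie in $\CR_0[\hbar^{-1}]$.
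\end{thm}

\begin{proof}
Put $\CK=\phi(\CW)\Psi(\CV)$, and let $\fp\subset\BT$ be a prime divisor. Then
$\BT_\fp$ is either $\BT$ or the kernel of a character. Suppose that neither $t_1$
nor $t_2$ is a root of unity on $\fp$, and that $\fp$ lies in no $\BT_\lambda$ with
$\lambda$ polar. By Lemma~\ref{fixed} the fixed locus of $\BT_\fp$ lies over the
vertex of $\fM^0$. So it is proper, and $\chi(X^d,\CK)$ has no pole along $\fp$.

Now let $\fp$ be a component of $\BT_\lambda$. The coefficient of
$x^{-r}y^{-s}e_\alpha$ in $\log\sg$ is a function $c:X^d\to\BA^1$ of character
$e^{-\lambda}$, which comes from $\fM^0$. By Lemma~\ref{fixed}, the image in
$\fM^0$ of the fixed locus of $\BT_\fp$ is a closed cone on which $c$ vanishes
only at the vertex. Hence $c$ is proper on the fixed locus. So the localized direct
image $c_*\CK$ is defined. It equals $\rho\cdot[\CO_{\BA^1}]$ for some $\rho$
regular along $\fp$, and
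$$\chi(X^d,\CK)=\rho/(1-e^{-\lambda}).$$
Restricting to $\BA^1\setminus0=\BT/\BT_\lambda$, we see that $\rho|_\fp$ is the
$\BT_\lambda$-equivariant Euler characteristic $\chi(c^{-1}(1),\CK)$.

The fixed locus in $c^{-1}(1)$ lies in $\Sigma_E$, so by~\ref{loc} we may compute
with Proposition~\ref{glue}. The fixed locus of $\BT_\fp$ in the smooth scheme
$\Bun_G^{d'}$ is the curve $\BT\cdot E$, and $c$ is a coordinate on it. So
$\widehat B$ is the product of a formal line with coordinate $c-1$ and of the
completion $\widehat B'$ of a representation of character $N_\fg-1$. No weight of
this representation is trivial on $\fp$. By property (ii) of $\Phi$, the function
$c\circ\Phi$ restricts to $c$ on $\widehat B\times\{\CF\}$ for each
$\CF\in\Sigma_0$. Therefore $\{c\circ\Phi=1\}$ projects isomorphically onto
$\widehat B'\times\widehat X_0$.

On $\Sigma_0$ we have $\Phi^*\Psi(\CV)=\Psi(N)\Psi(\CV)$, and by~\eqref{N} also
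$\Phi^*\CW_j=\sw_j(a')-\hbar\CV_j$. The map $a\mapsto a'$ takes $\fp$ into the
kernel of $\alpha(a)-r\ep_1+s\ep_2$, so the first paragraph applies to the image.
Thus $\rho|_\fp$ is $\Psi(N)/\be(N_\fg-1)$ times the value of $\chi(X^{d-d'},\CK)$
at $a'$.
\end{proof}

\begin{cor}\label{free}
If $f\in\CH$ and $f_{d'}=0$ for $|d'|<|d|$, then $f_d\in\BK[T]^W$. The map
$\phi\mapsto\langle\phi\rangle$ is a bijection $\BK[T]^W[[q]]\to\CH$.
\end{cor}

\begin{proof}
By~\eqref{res}, $f_d$ has no poles in $a$. The second claim follows by induction
on $|d|$, since $\langle\phi\rangle=\phi+O(q)$.
\end{proof}

\subsection{Exponentiation}\label{HJ}
We will use the following remark twice. Let $\partial=(\partial_j)$ be commuting
derivations of a ring of formal series. Suppose that they kill an element $h$ and
the coefficients of a polynomial $\phi$. Define $F_s$ by
$$e^{s\phi(h\partial)/h}\,e^{F/h}=e^{F_s/h}.$$
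If $F$ has no pole at $h=0$, then neither does any coefficient of $F_s$ as a series
in $s$. This follows by induction from the equation
$\partial F_s/\partial s=\phi\big(h\partial+(\partial F_s)\big)\cdot1$.

Let $z=(z_1,\ldots,z_l)$ be formal variables, and put $z\cdot\sw=\sum z_j\sw_j$.

\begin{prop}\label{exp}
If $\phi\in\BK_0[T]^W[[q]]$ vanishes at $q=0$, then
$\hbar\log\langle e^{(z\cdot\sw+\phi)/\hbar}\rangle\in\CR_0[[q,z]]$. The same
holds if $\phi$ also depends on $z$ as a formal power series.
\end{prop}

\begin{proof}
By~\ref{HJ}, applied to $\partial/\partial z_j$, we may assume that $\phi=0$. (If
$\phi$ depends on $z$, first replace $z$ in $\phi$ by new variables.) Put
$\CK=q^d\Psi(\CV)\exp(-\sum z_j\CV_j)$. Let $X_n$ be the disjoint union of the
$X^d$ on which $Q_1$ has degree $n$, and let $A_n=\chi(X_n,\CK)$. By
Theorem~\ref{poles} and symmetry, it suffices to show that $\log\sum A_n$ has at
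most a simple pole along $\fp=\{t_1=1\}$.

For a set $J$ of $n$ elements let $X_J\to\BA^J$ be the base change of
$Q_1:X_n\to\BA^{(n)}$. Then
$$\chi(X_J,\CK)=[n]!\,A_n,\qquad [n]!=\prod_{j=1}^n\frac{1-t_1^{-j}}{1-t_1^{-1}}.$$
For a partition $\pi$ of $J$ let $X_\pi\to\BA^J$ be the product of the $X_{J'}$
over its blocks $J'$. We have $\log\sum A_n[n]!/n!=\sum c_n/n!$, where
$$c_n=\sum_\pi\mu(\pi,\hat1)\,\chi(X_\pi,\CK).$$
Here $\mu$ is the M\"obius function of the lattice of partitions, and $\hat1$ is
the partition with one block.

A point $\mathbf x\in\BA^J$ defines the partition $\pi_{\mathbf x}$ according to
the equalities between its coordinates. The condition
$\pi\wedge\pi_{\mathbf x}=\pi'\wedge\pi_{\mathbf x}$ defines an open subset of
$\BA^J$. Over it, factorization identifies both $X_\pi$ and $X_{\pi'}$ with
$X_{\pi\wedge\pi'}$. Gluing along these open sets, we get a morphism of
nonseparated schemes $\widetilde X\to\widetilde\BA$, covered by the charts
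$X_\pi\to\BA^J$. The bundles $\CV_\nu$ glue, and so does $\CK$.

The fixed locus of $\BT_\fp$ is closed in $\widetilde X$, and by Lemma~\ref{fixed}
it is proper over $\widetilde\BA$. Its complement is a finite union of invariant
quasiprojective strata without fixed points. So, after localization at $\fp$, the
class $\CK$ comes from the fixed locus, and we can push it forward to
$\widetilde\BA$. By noetherian induction, the result is a combination of the
structure sheaves of invariant irreducible closed subsets, with coefficients
regular along $\fp$.

Consider one such subset. Let $\mathbf x\in\BA^J$ be the image of its generic
point. There is a partition $\pi_0\le\pi_{\mathbf x}$ such that the subset meets
the chart $\pi$ in the closure of $\mathbf x$ if $\pi\wedge\pi_{\mathbf x}=\pi_0$,
and does not meet it otherwise. Weisner's identity~\cite[Corollary~3.9.3]{st}, for
the interval $[\pi_0,\hat1]$, says that
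$$\sum_{\pi\wedge\pi_{\mathbf x}=\pi_0}\mu(\pi,\hat1)=0
\qquad\text{if }\pi_{\mathbf x}\ne\hat1.$$
So only the small diagonal and the origin contribute to $c_n$. Their Euler
characteristics are $(1-t_1^{-1})^{-1}$ and $1$. Hence $c_n$ has at most a simple
pole along $\fp$.

It remains to remove the factors $[n]!/n!$. We expand everything in $\ep_1$. The
sum $\sum_{j\le n}j^i$ is a polynomial in $n$ of degree $i+1$. Therefore
$\log([n]!/n!)=\psi(\ep_1n,\ep_1)/\ep_1$ for a power series $\psi$ without terms of
degree less than $2$. Multiplication of $q^d$ by $n=|\bn(d)|$ is a derivation. So
we can apply~\ref{HJ} with $h=\ep_1$ and $s=-1$; all the series involved converge
in the $(\ep_1,q)$-adic topology.
\end{proof}

\subsection{Normalization}
Any $f\in\CR$ expands in the dominant chamber as $\sum c_\mu e^{\mu(a)}$, where
$\mu$ runs through finitely many translates of the negative root cone. Only
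finitely many of these $\mu$ are dominant. We set
$$[f]_+=\sum_{\mu\ \rm dominant}c_\mu\sum_{\mu'\in W\mu}e^{\mu'(a)}.$$
This is a projection of $\CR$ onto $\BK[T]^W$. It takes $\CR_0$ to $\BK_0[T]^W$.

\begin{thm}\label{Z}
There is a unique $Z(z)\in\CH[[z]]$, equal to $1$ at $q=z=0$, such that
$$[\hbar\log Z(z)]_+=z\cdot\sw.$$
It is symmetric in $t_1,t_2$, and $\hbar\log Z(z)\in\CR_0[[q,z]]$. It has the form
$\langle e^{(z\cdot\sw+\phi)/\hbar}\rangle$ with $\phi$ as in
Proposition~\ref{exp}.
\end{thm}

\begin{proof}
Adding $q^dz^\nu\psi$ to $\phi$, for $\psi\in\BK_0[T]^W$, changes
$\hbar\log\langle e^{(z\cdot\sw+\phi)/\hbar}\rangle$ by $q^dz^\nu\psi$ plus terms
of higher order. By Proposition~\ref{exp} we can therefore choose the coefficients
of $\phi$ one after another in $\BK_0[T]^W$. The first coefficient at which two
solutions differ lies in $\BK[T]^W$ by Corollary~\ref{free}. It is killed by
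$[\ ]_+$, so it is zero. The same corollary shows that $\CH$ is stable under the
exchange of $t_1$ and $t_2$, so the symmetry follows from uniqueness.
\end{proof}

We call $Z=Z(0)=\sum q^dZ_d$ the \emph{partition function}. The schemes $X^d$ and
the counterterm $\phi$ depend on the list $(V_\nu)$, but $Z$ does not.

\subsection{Examples}\label{examples}

\subsubsection{$SL_2$}
For $R=C=0$ and $r=s=1$ we have $N_\fg=(1+t_1)(1+t_2)$. Writing
$\tau=(t_1t_2)^{-1}$, we get from~\eqref{res}
$$Z_1=\frac{1+\tau}{\hbar\,(1-\tau e^{\alpha(a)})(1-\tau e^{-\alpha(a)})}.$$
This is the character of the ring of functions on $\BA^2\times(\BA^2/\pm1)$.

\subsubsection{$SL_N$}
Let $R$ and $C$ consist of $f$ and $c$ copies of $\BC^N$, where $f-N\le c\le N$.
For $\phi=1$ the proof of Theorem~\ref{poles} also works with the list consisting
of $\BC^N$ alone. Then $X^d$ is the Gieseker space, and $\langle1\rangle$ is
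Nekrasov's sum over the $N$-tuples of partitions. As $a$ goes to infinity in a
real direction $\xi$, the term with partitions of sizes $d_j$ grows with exponent
$$\sum_jd_j\Big(c\,\xi_j+f\max(0,-\xi_j)-\sum_i|\xi_i-\xi_j|\Big).$$
This is nonpositive, since $\sum_i|\xi_i-\xi_j|\ge N|\xi_j|$. So
$[\log\langle1\rangle]_+$ does not depend on $a$. Thus $Z$ is Nekrasov's function,
up to a factor independent of $a$.

\section{Blowup equations}

\subsection{The blowup product}
The tangent weights at the two fixed points of the blowup of $\BA^2$ are
$\ep'=(\ep_1,\ep_2-\ep_1)$ and $\ep''=(\ep_1-\ep_2,\ep_2)$. Let $\hbar',\hbar''$ be
the corresponding values of $\hbar$. For $n\in Q^\vee$ we set
$$L_U(n)=\frac{\ch_U(a)}{\hbar}-\frac{\ch_U(a+\ep_1n)}{\hbar'}
-\frac{\ch_U(a+\ep_2n)}{\hbar''}=\sum_{w\in U}e^{w(a)}\ell_{w(n)}.$$
The sum is over the weights of $U$ with multiplicities, and
$$\ell_p=\sum_{\substack{i,j\ge0\\ i+j<-p}}t_1^{-i}t_2^{-j}\quad(p\le0),\qquad
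\ell_p=\sum_{\substack{i,j\ge1\\ i+j\le p}}t_1^it_2^j\quad(p\ge0).$$
In both cases $\ell_p$ has $\binom p2$ terms. For a \emph{flux} $k\in\BZ^I$ we put
$$\Omega_{k,n}=q^{d(n)}\,e^{k\cdot(a,n)}\,(t_1t_2)^{k\cdot d(n)}\,
\frac{\Psi(L(n))}{\be(L_\fg(n))},$$
and we define
\begin{equation}\label{star}
f*_kg=\sum_{n\in Q^\vee}\Omega_{k,n}\;
f(a+\ep_1n,\ \ep',\ qt_1^k)\;g(a+\ep_2n,\ \ep'',\ qt_2^k).
\end{equation}
Here $qt^k$ means $(q_it^{k_i})_{i\in I}$, and the masses are not shifted.

\begin{thm}\label{product}
If $f,g\in\CH$, then $f*_kg\in\CH$ for every $k$.
\end{thm}

\begin{proof}
Clearly $h=f*_kg$ lies in $\CR^W[[q]]$. We may check the conditions on its poles
for very general numerical masses and very general real $0<\ep_1<\ep_2$. Then $\ep$
and $\ep'$ have signs $(+,+)$, and $\ep''$ has signs $(-,+)$.

\emph{The perturbative factor.} For an auxiliary mass $m_0$ we have
$$\det M=(-e^{-m_0})^{\rk M}\,\be\big((e^{m_0}M)^*\big)/\be(e^{m_0}M).$$
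The ranks of $N_C$ and $L_C(n)$ are $\kappa_C$ times the exponents of $q$
in~\eqref{res} and in $\Omega_{k,n}$. So after rescaling $q$ we may replace
$\det M_C$ in $\Psi$ by this ratio of two factors $\be$.

If $M$ is a character divided by a product of factors $1-t_1^it_2^j$, we expand it
in monomials in $t_1,t_2$ whose values tend to infinity. Then $\be(M)$ is a
convergent product, and it is multiplicative in $M$. We apply this to $M$ and to
$M^*$ separately, and define a $W$-invariant meromorphic function on $T$ by
$$\Gamma(a,\ep)=\be\Big(\sum_{\alpha\in\Delta}e^{\alpha(a)}/\hbar\Big)\Big/
\Psi(\ch(a)/\hbar).$$
By multiplicativity,
\begin{equation}\label{gamma}
\Gamma(a,\ep)\,\frac{\Psi(L(n))}{\be(L_\fg(n))}
=\Gamma(a+\ep_1n,\ep')\,\Gamma(a+\ep_2n,\ep'').
\end{equation}

\emph{A symmetric form of~\eqref{res}.} Fix $\alpha$, and put
$\delta=d(\alpha^\vee)$. Choose a general $a_0$ with $e^{\alpha(a_0)}=1$. For any
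$r,s\in\BZ$ and a small complex number $\lambda$ we set
$$a_{r,s}=a_0+\tfrac12(\lambda-r\ep_1-s\ep_2)\alpha^\vee,\qquad
\mathbf f_{r,s}(\lambda)=q^{-rs\delta/2}\,(\Gamma f)(a_{r,s}).$$
Invariance under the reflection $s_\alpha$ gives
\begin{equation}\label{weyl}
\mathbf f_{-r,-s}(\lambda)=\mathbf f_{r,s}(-\lambda).
\end{equation}

For the signs $(+,+)$ we have $1/\hbar=\sum_{i,j\ge1}t_1^it_2^j$. So at $\lambda=0$
the function $\Gamma(a_{r,s})$ has a simple zero if $rs>0$, and is regular and
nonzero otherwise. For the signs $(-,+)$ we have
$1/\hbar=-\sum_{i\le0<j}t_1^it_2^j$. So it has a simple pole if $rs\le0$ and
$s\ne0$, and is regular and nonzero otherwise. For $r,s\ge1$ we have
$a_{r,s}'=a_{-r,s}$, and in both cases~\eqref{N} gives
$$\frac{\Psi(N)}{\be(N_\fg-1)}=\lim_{\lambda\to0}\,(1-e^{-\lambda})
\frac{\Gamma(a_{-r,s})}{\Gamma(a_{r,s})}.$$
Together with~\eqref{weyl}, this yields the following two statements.

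(a) For the signs $(+,+)$, the conditions defining $\CH$ say exactly that every
$\mathbf f_{r,s}$ is regular at $0$, and that $\mathbf f_{r,s}(0)$ is even in $r$.
By~\eqref{weyl}, this is the same as being even in $s$.

(b) For the signs $(-,+)$ and $g\in\CH$, every $\mathbf g_{r,s}$ has at most a
simple pole at $0$. Its residue is even in $r$, and hence odd in $s$.

\emph{Cancellation.} Consider the terms of~\eqref{star} with $n$ in one coset of
$\BZ\alpha^\vee$. Write $n=n_0+\frac12(r+s-p)\alpha^\vee$ with $\alpha(n_0)=0$. Then
$n_0$ is fixed, and $p$ runs through a residue class modulo $2$, which does not
change when $s$ changes sign. The point $a_{r,s}+\ep_1n$ is the point with indices
$(p,s)$ for the weights $\ep'$ and the base point $a_0+\ep_1n_0$. Likewise,
$a_{r,s}+\ep_2n$ has indices $(r,p)$ for $\ep''$ and $a_0+\ep_2n_0$.

Put $\varkappa=k\cdot\delta$. The number $e^{k\cdot(a_0,n)}$ is constant on the
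coset. Using~\eqref{gamma}, we find that the coset contributes to
$\mathbf h_{r,s}(\lambda)$ a constant, independent of $r,s,\lambda$, times
\begin{equation}\label{coset}
e^{\varkappa\lambda(r+s)/2}\sum_pc_p\,e^{-\varkappa\lambda p/2}\,
\mathbf f_{p,s}(\lambda)\,\mathbf g_{r,p}(\lambda),
\end{equation}
where
$$c_p=q^{(r^2+s^2+p^2)\delta/4}\,t_1^{\varkappa(s^2+p^2-r^2)/4}\,
t_2^{\varkappa(r^2+p^2-s^2)/4}.$$
Note that $c_p$ is even in $p$ and in $s$. By (a) and (b), the residue of the
$p$-th term is odd in $p$. So~\eqref{coset} is regular at $\lambda=0$, and the
factor in front of the sum does not affect its value there.

Put $\varphi_p=\mathbf f_{p,s}-\mathbf f_{p,-s}$. By (a) we have $\varphi_p(0)=0$.
By~\eqref{weyl} we have $\varphi_{-p}(\lambda)=-\varphi_p(-\lambda)$, so
$\varphi'_p(0)$ is even in $p$. The difference between the values
of~\eqref{coset} at $\lambda=0$ for $s$ and for $-s$ is
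$$\sum_pc_p\,\varphi'_p(0)\operatorname{Res}_{\lambda=0}\mathbf g_{r,p}.$$
It vanishes by (b). Thus $h$ satisfies the conditions of (a).
\end{proof}

\subsection{Growth at infinity}\label{growth}
Fix a dominant $\xi\in Q^\vee$ with a nonzero component in each simple factor. For
$f=\sum c_\mu e^{\mu(a)}\in\CR$ we set $\deg f=\max\{\mu(\xi):c_\mu\ne0\}$. This is
the order of growth of $f$ along the cocharacter $\xi$, and it is additive in
products. Note that $\deg[f]_+\le\deg f$. Every nonzero dominant weight is positive
on $\xi$. Hence an element of $\BK[T]^W$ of nonpositive degree lies in $\BK$.

Writing $x_-=\max(0,-x)$, we find that the degree of $\Omega_{k,n}$ is
\begin{multline*}
\gamma_k(n)=k\cdot(\xi,n)+\sum_{w\in C}w(\xi)\binom{w(n)}2\\
+\sum_{w\in R}w(\xi)_-\binom{w(n)}2
-\sum_{\alpha\in\Delta}\alpha(\xi)_-\binom{\alpha(n)}2.
\end{multline*}
This is a polynomial in $n$ of degree at most $2$. We call the flux $k$
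\emph{bounded} if $\gamma_k(n)\le0$ for all $n\in Q^\vee$. We call it \emph{strict}
if $\gamma_k(n)<0$ for all $n\ne0$.

\begin{thm}\label{blowup}
Suppose that three fluxes $k^0-\mathbf1,\ k^0,\ k^0+\mathbf1$ are bounded. Then
$\deg Z_d\le0$ for all $d$. For every bounded flux $k$ we have
$$Z*_kZ=\Lambda_kZ$$
with $\Lambda_k\in\BK[[q]]$ independent of $a$. If $k$ is strict, then
$\Lambda_k=1$.
\end{thm}

\begin{proof}
We use induction on $|d|$. Suppose that the first two claims hold in the orders
less than $|d|$, and let $\Lambda_k^<$ be the part of $\Lambda_k$ found so far. By
Theorem~\ref{product} the series $Z*_kZ-\Lambda^<_kZ$ lies in $\CH$. By
Corollary~\ref{free} its coefficient $\phi_k$ of $q^d$ lies in $\BK[T]^W$. Modulo
the elements of nonpositive degree, this says that
\begin{equation}\label{vdm}
t_1^{k\cdot d}Z_d(a,\ep')+t_2^{k\cdot d}Z_d(a,\ep'')-Z_d(a,\ep)\equiv\phi_k.
\end{equation}
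For our three fluxes this is a Vandermonde system with the distinct nodes
$t_1^{|d|},t_2^{|d|},1$. Hence $Z_d\equiv\phi$ for some $\phi\in\BK[T]^W$. By the
induction hypothesis, the coefficient of $q^d$ in $\log Z$ is also congruent to
$\phi$. Since $[\log Z]_+=0$, we get $\deg\phi\le0$, and so $\deg Z_d\le0$.
Now~\eqref{vdm} shows that $\phi_k\in\BK$ for every bounded $k$. We take $\phi_k$
as the next coefficient of $\Lambda_k$.

Let $k$ be strict. On the elements of nonpositive degree, taking the part of degree
$0$ is a ring homomorphism. It kills all the terms of~\eqref{star} with $n\ne0$.
Apply it to the blowup equation, take logarithms, and extract the coefficient of
$e^0$. This coefficient vanishes for $\log Z$, so $\log\Lambda_k=0$.
\end{proof}

If the three fluxes are strict, the same Vandermonde system expresses $Z_d$ through
the coefficients of lower order. So in this case $Z$ is the only solution of the
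three blowup equations with constant term $1$. This is the recursion used
in~\cite{kklls}.

\begin{cor}\label{list}
Let $C=0$, and let $(G,R)$ be one of the following:

\textup{(a)} $G_2,F_4,E_6$ or $E_7$, with a multiple of
$\mathbf7,\mathbf{26},\mathbf{27}$ or $\mathbf{56}$ respectively;

\textup{(b)} $Sp_{2l}$ with a multiple of $\BC^{2l}$;

\textup{(c)} $Spin_N$, $N\ge7$, with $v<N-4$ vector representations and with spinor
representations of total dimension $8s<64$ \textup(for $N=8$, equally many of each
chirality\textup).

Suppose that $b=h^\vee-\kappa_R/2\ge0$. Then Theorem~\ref{blowup} applies, the
fluxes $0\le k\le b$ are strict, and $Z*_kZ=Z$ for all of them.
\end{cor}

\begin{proof}
Let $\xi$ be the coroot of the highest root, and put $p=(\xi,n)$. The weights of
$R$ satisfy $|w(\xi)|\le1$, and $G$ has no cubic invariant. Hence
$$4\gamma_k(n)=2(2k-b)p-\tau(n),\qquad
\tau(n)=\tr_\fg(\xi^2n^2)-\tr_R(\xi^2n^2)-4p^2.$$
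It suffices to show that $\tau(n)>0$ and $\tau(n)\ge2(b+2)|p|$ for $n\ne0$. Then
the fluxes $-1\le k\le b+1$ are bounded, and the fluxes $0\le k\le b$ are strict.

(a) Every quartic invariant is a multiple of $(a,a)^2$. Evaluating at $\xi$, we get
$\tr_\fg a^4-\tr_Ra^4=(b+6)(a,a)^2$. Polarization gives
$$\tau(n)=4(n,n)+\tfrac23\,b\,\big((n,n)+p^2\big).$$
Since $(n,n)\ge\max(2,p^2/2)$ and $p$ is an integer, we have $(n,n)\ge|p|$ and
$(n,n)+p^2\ge3|p|$.

(b) In the standard coordinates $p=2n_1$, and
$\tau(n)=(b+2)p^2+4\sum_{j>1}n_j^2$.

(c) Here $p=n_1+n_2$ and $b=N-2-v-s$, and
$$\tau(n)=(b+2)p^2+(N-4-v)(n_1-n_2)^2+(8-s)\sum_{j>2}n_j^2.$$
Only the case $|p|=1$ needs a check. Then $n_1-n_2$ is odd, and so is
$\sum_{j>2}n_j$. Hence $\tau(n)\ge2b+8$.
\end{proof}

In case (a), the condition $b\ge0$ allows at most $4,3,4,3$ copies. There are three
strict fluxes when $b\ge2$, that is, for at most $2,2,3,2$ copies.

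\section{Seiberg--Witten geometry}

\subsection{Weights}
{\bf Assumption.} In this section three fluxes $k^0-\mathbf1,k^0,k^0+\mathbf1$ are
strict.

The quadratic part of $\gamma_k$ is then negative definite. Indeed, it is negative
semidefinite and rational, and a null vector $n$ could not have
$\gamma_k(\pm n)<0$. So there is $\eta>0$ such that $\gamma_k(n)\le-\eta|d(n)|$ for
these three fluxes and all $n$. For $f\in\CR$ we define the \emph{weight} of
$q^dz^\nu f$ to be
$$\deg f+\eta|d|-\sum_j\nu_j\deg\sw_j.$$
The weight of a series is the supremum of the weights of its terms. For our three
fluxes $\Omega_{k,n}$ has nonpositive weight. The recursion after
Theorem~\ref{blowup} then shows that $Z$ has nonpositive weight.

\begin{lem}\label{weight}
The series $Z(z)$ has nonpositive weight.
\end{lem}

\begin{proof}
By Corollary~\ref{free}, the map $[\ ]_+:\CH\to\BK[T]^W[[q]]$ is bijective. Denote
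its inverse by $\phi\mapsto Z^\phi$. We claim that this inverse does not increase
weights. We prove the claim for the coefficient of $q^d$ by induction on $|d|$. By
linearity we may take for $\phi$ the sum over one $W$-orbit.

Put $f=Z^\phi$ and $h=f*_kZ$, where $k$ is one of our fluxes. Then $h\in\CH$, so
$h=\sum q^{d'}Z^{[h_{d'}]_+}$, with $[h_0]_+=\phi$. By induction, the terms of $h$
of order less than $|d|$ have weight at most $\deg\phi$. Now compare the
coefficients of $q^d$ in the two expressions for $h$. Modulo the terms of weight at
most $\deg\phi$, we get
$$q^dt_1^{k\cdot d}f_d(a,\ep')\equiv q^d\big(f_d(a,\ep)+[h_d]_+\big).$$
Using two fluxes we find that $q^df_d\equiv q^d\psi$ with $\psi\in\BK[T]^W$. As
$[f_d]_+=0$, it follows that $q^d\psi\equiv0$. This proves the claim.

Each coefficient of $Z(z)$ is the corresponding coefficient of $\log Z(z)$ plus a
polynomial in the coefficients of lower order. Since $[\log Z(z)]_+$ has weight $0$,
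the lemma follows from the claim by induction on the order in $(q,z)$.
\end{proof}

\subsection{The prepotential and the theta function}\label{theta}
By Theorem~\ref{Z} we have an expansion
$$\ep_1\ep_2\log Z(z)=F_0+(\ep_1+\ep_2)F_1+O(\ep^2).$$
We put $u_j=\partial F_0/\partial z_j|_{z=0}=\sw_j(a)+O(q)$. The \emph{prepotential}
is
\begin{multline*}
\sF=-\tfrac12(a,a)\cdot\log q-\tfrac16\tr_Ca^3
-\sum_{\alpha\in\Delta}\Li_3(e^{-\alpha(a)})\\
+\sum_j\sum_{w\in R_j}\Li_3(e^{-w(a)-m_j})+F_0|_{z=0}.
\end{multline*}

Let $\widehat Z(z)$ be the sum~\eqref{star} with $k=k^0$, in which the first factor
is $Z((1-t_1^{-1})z)$ and the second factor is $Z((1-t_2^{-1})z)$. By
Theorem~\ref{product} it lies in $\CH[[z]]$. The $n$-th term of $\widehat Z(z)/Z$ is
$\Omega_{k,n}$ times the exponential of a combination of three logarithms. This
combination could have simple poles along $\ep_1=0$, $\ep_2=0$ and $\ep_1=\ep_2$.
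Along each of these divisors two residues cancel, in the last case by the symmetry
of $Z(z)$. Hence $\widehat Z(z)/Z\in\CR_0[[q,z]]$, and we can define
$$\sigma(z)=\big(\widehat Z(z)/Z\big)\big|_{t_1=t_2=1}.$$

To compute $\sigma$, restrict $F_0$ and $F_1$ to the curve
$s\mapsto(a+sn,\ qe^{sk},\ (1-e^{-s})z)$. At $\ep=0$ the combination of logarithms
equals $-\frac12F_0''(0)+F_1'(0)$ plus a term independent of $n$ and $z$. The value
of $\Omega_{k,n}$ is found by replacing each $\ell_p$ with $\binom p2$. Let
$\mathcal U$ be the set of the $(a,m)$ where all the $e^{\alpha(a)}$ and
$e^{w(a)+m_j}$ differ from $1$. Locally on $\mathcal U$ we obtain
\begin{equation}\label{sigma}
\sigma(z)=\sum_{n\in Q^\vee}q^{d(n)}e^{\sQ(n,z)}.
\end{equation}
Here $\sQ$ is a polynomial in $(n,z)$ of degree at most $2$. Its coefficients are
power series in $q$ over the holomorphic functions of $(a,m)$. Its terms of degree
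$2$ that involve $n$ are
\begin{equation}\label{quad}
-\tfrac12\partial_n^2\sF-d(n)\cdot\log q-\sum_jz_j\,\partial_nu_j,
\end{equation}
where $\partial_n$ is the derivative in $a$ in the direction $n$.

\begin{prop}\label{poly}
Every Taylor coefficient of $\sigma(z)$ is a polynomial in $u_1,\ldots,u_l$, the
$q_i$ and the $e^{\pm m_j}$.
\end{prop}

\begin{proof}
For $\mu\in\BN^l$ put $Z^{(\mu)}=(\hbar\partial_z)^\mu Z(z)|_{z=0}\in\CH$. Its
constant term is $\sw^\mu$. By Lemma~\ref{weight} its weight is at most
$\deg\sw^\mu$. By Theorem~\ref{Z} the ratio $Z^{(\mu)}/Z$ lies in $\CR_0[[q]]$, and
it equals $u^\mu$ at $t_1=t_2=1$.

Let $h$ be a Taylor coefficient of $\widehat Z(z)$. Then $h\in\CH$ and
$h/Z\in\CR_0[[q]]$. By Lemma~\ref{weight} the weight of $h$ is at most some number
$M$. By Corollary~\ref{free}, a coefficient $h_d$ of lowest order lies in
$\BK[T]^W\cap\CR_0=\BK_0[T]^W$. The monomials $\sw^\mu$ are triangular with respect
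to the orbit sums in the dominance order. So $h_d$ is a $\BK_0$-combination of
monomials with $\deg\sw^\mu+\eta|d|\le M$. Subtracting the same combination of the
$q^dZ^{(\mu)}$ preserves the three properties of $h$.

Continuing in this way, we write $h$ as a $\BK_0$-combination of the
$q^dZ^{(\mu)}$ with $\deg\sw^\mu+\eta|d|\le M$. There are only finitely many such
pairs $(d,\mu)$. It remains to divide by $Z$ and to put $t_1=t_2=1$.
\end{proof}

\begin{thm}\label{conv}
Near every $(a,m)$ with $e^a$ regular, the series $F_0|_{z=0}$ and $u_j$ converge
uniformly for sufficiently small $q$. Near every point of $\mathcal U$, so do the
coefficients of $\sQ$.
\end{thm}

\begin{proof}
Fix a point of $\mathcal U$. The map $\sw:T\to\BA^l$ is \'etale at the regular
elements. So $v=(u,m,q)$ is a system of formal coordinates at this point and $q=0$.
Let $\mathcal S$ be the ring of formal power series in these coordinates, with
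maximal ideal $\mathfrak m$.

The Taylor coefficients of the right hand side of~\eqref{sigma} are analytic
functions of $q$ and of the coefficients of $\sQ$. By Proposition~\ref{poly} they
are equal to given polynomials in $u,e^{\pm m},q$. Thus $\sQ$ is a formal solution
of a system of analytic equations, which we may take to be finite by noetherianity.
Artin's theorem~\cite{a} provides convergent solutions $\sQ'$ agreeing with $\sQ$
to any prescribed order. We show that $\sQ'=\sQ$ if this order is large.

The linearization of the system is the $\mathcal S$-linear map
$$\mathsf L:\delta\mapsto\sum_nq^{d(n)}\delta(n,z)\,e^{\sQ(n,z)}\in\mathcal S[[z]],$$
defined on the polynomials $\delta$ of degree at most $2$. We claim that it is
injective. Divide by $e^{\sQ(0,z)}$, and make the invertible linear change of
variables $\zeta=\sum z_j\,d_au_j\in\ft^*$. By~\eqref{quad}, the equation
$\mathsf L\delta=0$ becomes $\sum c_n\delta(n,\zeta)e^{-\zeta(n)}=0$, where the
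$c_n\in\mathcal S$ are nonzero and tend to $0$. Modulo any power of $\mathfrak m$
the sum is finite, and distinct exponentials are linearly independent over the
polynomials. Hence $\delta(n,\zeta)=0$ for all $n$, and $\delta=0$.

So $\mathsf L$ has a nonzero maximal minor $J$. Suppose that $\delta=\sQ'-\sQ$ is
nonzero, of order $M$. Then $\mathsf L\delta\equiv0$ modulo $\mathfrak m^{2M}$.
Hence $J\delta\equiv0$ modulo $\mathfrak m^{2M}$, and $M\le\operatorname{ord}J$.
Thus $\sQ'=\sQ$ for a close enough approximation, and $\sQ$ converges as a function
of $v$.

We now return to the coordinate $a$. Write $u=\sw(a^0)$, and solve for
$a=a(a^0,m,q)=a^0+O(q)$. This series is $W$-equivariant in $a^0$. By~\eqref{quad}
the matrix $\partial u/\partial a$ converges as a function of $v$. So
$\partial a/\partial a^0$ converges locally on $\mathcal U$. The fibers of
$\mathcal U$ over the masses are connected, so we can integrate along paths from
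$a^0$ to $wa^0$, $w\in W$. Since $\sum_wa(wa^0)=0$, we conclude that $a$ converges.
Hence $u$, $\sQ$ and $\partial_a^2F_0|_{z=0}$ converge as functions of $(a,m,q)$.

The same averaging proves the convergence of $\partial_aF_0|_{z=0}$. The function
$F_0|_{z=0}$ has mean zero on the compact torus through a general real dominant
point, because $[\log Z]_+=0$. So it converges as well. The maximum principle in $m$
removes the condition $e^{w(a)+m_j}\ne1$ for $F_0|_{z=0}$ and $u_j$.
\end{proof}

\subsection{The integrable system}
For $(a,m)\in\mathcal U$ and small nonzero $q_i$, the real part of $\partial_a^2\sF$
is positive definite. So for $v=(u,e^m,q)$ in a small ball $\mathcal D$ we have a
principally polarized abelian variety
$$A_v=\ft^*\big/\big(2\pi\sqrt{-1}\,P+\{d_a\partial_n\sF:n\in Q^\vee\}\big).$$
Its period lattice consists of closed $1$-forms in $a$. So for fixed $(m,q)$ the
canonical symplectic form of $T^*\ft$ descends to the total space of this family.

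\begin{thm}\label{sw}
There exist a dense Zariski open subset $B\subset\Spec\BC[u,e^{\pm m},q^{\pm1}]$, a
principally polarized abelian scheme $\CA\to B$ of relative dimension $l$, and an
algebraic $2$-form $\omega$ on $\CA$, relative to the parameters $(e^m,q)$, with the
following properties.

\textup{(a)} For fixed parameters, $\omega$ is symplectic and the fibers of
$\CA\to B$ are Lagrangian.

\textup{(b)} After shrinking $\mathcal D$, the restriction of $(\CA,\omega)$ to
$\mathcal D$ is the family $A_v$ with the form induced from $T^*\ft$.

Thus $a$ and $\partial\sF/\partial a$ are the action variables of an algebraic
integrable system.
\end{thm}

\begin{proof}
Identify $\BC^l$ with $\ft^*$ by $z\mapsto\sum z_j\,d_au_j$. By~\eqref{sigma}
and~\eqref{quad}, $\sigma(z)$ is a translate of the Riemann theta function of
$A_v$, multiplied by the exponential of a quadratic polynomial. So it is a section
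of a line bundle $\mathcal L_v$ that gives the principal polarization.

We recall that $\mathcal L_v^3$ is very ample, that it has $3^l$ independent
sections, and that its theta group acts irreducibly on them~\cite[\S\S16,17,23]{m}.
The functions
$$z\mapsto\sigma(z+z')\,\sigma(z+z'')\,\sigma(z-z'-z'')$$
are sections of $\mathcal L_v^3$. Their span is stable under the theta group, so it
is the whole space of sections. Their Taylor coefficients in $(z',z'')$ have the
same span. After shrinking $\mathcal D$, we can choose $3^l$ of these coefficients,
$\theta_i(z)$, that form a basis for all $v\in\mathcal D$. Put
$\BC[v]=\BC[u,e^{\pm m},q^{\pm1}]$. By Proposition~\ref{poly} we have
$\theta_i\in\BC[v][[z]]$.

Let $\CA\subset\Spec\BC[v]\times\BP^{3^l-1}$ be defined by all the homogeneous
relations between the $\theta_i$ over $\BC[v]$. In each degree these relations are
the kernel of a matrix over $\BC[v]$. This kernel commutes with specialization
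outside a proper closed subset. So $\CA_v\supset A_v$ for all $v\in\mathcal D$, with
equality for very general $v$.

It follows that over a dense open set $B$ the morphism $\CA\to B$ is smooth and
projective, with connected fibers of dimension $l$, and has the section
$[\theta_i(0)]$. Then $\CA_v=A_v$ for all $v\in B\cap\mathcal D$. A smooth
projective morphism with a section over a connected base is an abelian scheme as
soon as one fiber is an abelian variety~\cite[Theorem~6.14]{git}. The polarization
defined by $\CO(1)$ has kernel $\CA[3]$, so it is three times a principal
polarization.

The tangent vectors $\partial/\partial z_j$ at $z=0$ are algebraic sections of
$\Lie\CA$. After shrinking $B$ they form a basis. We identify $\Lie\CA$ with the
cotangent bundle of $B$ relative to the parameters by
$\partial/\partial z_j\mapsto du_j$. The period lattice consists of closed
$1$-forms over $\mathcal D\cap B$, and so everywhere, by analytic continuation.
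Hence $\sum du_j\wedge dz_j$ descends to a holomorphic form $\omega$ on $\CA$
satisfying (a) and (b).

It remains to see that $\omega$ is algebraic. The direct image on $B$ of the sheaf
of relative $2$-forms is coherent, and it commutes with analytification. It has a
filtration whose quotients embed into $\Omega^2$, $\Omega^1\otimes(\Lie\CA)^*$ and
$\Lambda^2(\Lie\CA)^*$, where $\Omega^\bullet$ denotes the relative forms on $B$.
Multiplication by $2$ on $\CA$ acts on these quotients by $1,2,4$. So the eigensheaf
with eigenvalue $2$ is an algebraic subsheaf of $\Omega^1\otimes(\Lie\CA)^*$. The
form $\omega$ is a holomorphic section of this eigensheaf, and its image
$\sum du_j\otimes dz_j$ is algebraic. Hence $\omega$ is algebraic.
\end{proof}

Theorems~\ref{conv} and~\ref{sw} apply to all the theories of Corollary~\ref{list}
with $b\ge2$. The following statement would cover the remaining ones.

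\begin{conj}
Theorems~\ref{conv} and~\ref{sw} remain true if $k^0$ is strict and the fluxes
$k^0\pm\mathbf1$ are only bounded.
\end{conj}

\end{document}
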